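\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\NZ}{\text{\rm NZ}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Self-reciprocal polynomials with bounded integer coefficients have at least
$(\log|P(1)|)^{2-o(1)}$ unimodular zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Littlewood asked how few zeros a sum of $N$ cosines with distinct non-negative integer
frequencies can have in a period. More generally, let $P$ be a self-reciprocal polynomial
with integer coefficients of modulus at most $M$. Erd\'elyi proved that, for fixed $M$, it has
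at least $(\log\log\log|P(1)|)^{1-o(1)}$ zeros on the unit circle, and Bedert improved this
to $(\log\log|P(1)|)^{1-o(1)}$. We show that the number of these zeros is at least
$$\frac{c}{M^2}\,\frac{(\log|P(1)|)^2}{(\log\log|P(1)|)^6}-1$$
with an absolute constant $c>0$. In particular, Littlewood's sums change sign at least
$(\log N)^{2-o(1)}$ times in a period. The main step is an almost sharp bound for the number
of scales met by the spectrum of a non-negative trigonometric polynomial which has no small
blocks of coefficients.
\end{abstract}

\section{Introduction and Notation.}

For a finite set $S\subset\Z$ we write $M=M(S):=\max\{|s|:s\in S\}$, and ${\mathcal P}_n(S)$
stands for the polynomials $P(z)=\sum_{j=0}^n a_jz^j$ with all $a_j\in S$. Such a $P$ is
self-reciprocal if $a_j=a_{n-j}$ for all $j$. We denote by $\NZ(P)$ the number of its zeros
on the unit circle, counted with multiplicity. If $P\in{\mathcal P}_{2n}(S)$ is
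self-reciprocal, then $T(t):=P(e^{it})e^{-int}$ is real and even. We denote by $\NZ^*(T)$ the
number of its sign changes in a period, so $\NZ(P)\geq\NZ^*(T)$.

Problem 22 in Littlewood's book \cite{Lit} asks for the least number of zeros in a period of
$\sum_{j=1}^N\cos(n_jt)$, where $0\leq n_1<\cdots<n_N$ are integers. Littlewood suggested
that it is about $N$. Borwein, Erd\'elyi, Ferguson, and Lockhart \cite{BEFL} disproved this.
Examples with $O((N\log N)^{2/3})$ zeros were later given by Ju\v skevi\v cius and
Sahasrabudhe \cite{JS} and by Konyagin \cite{Kon2}.

That the number of zeros tends to infinity with $N$ was shown independently by Erd\'elyi
\cite{Erd1} and Sahasrabudhe \cite{Sah}. The latter obtained the lower bound
$(\log\log\log|P(1)|)^{1/2-o(1)}$ for every fixed finite $S\subset\Z$. Our starting point
is the main theorem of Erd\'elyi's paper \cite{Erd2}.

\begin{thm}
Let $S\subset\Z$ be finite, let $P\in{\mathcal P}_{2n}(S)$ be self-reciprocal with $|P(1)|$
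large, and let $T(t):=P(e^{it})e^{-int}$. Then, with an absolute constant $c>0$,
$$\NZ^*(T)\geq\frac{c}{1+\log M}\,\frac{\log\log\log|P(1)|}{\log\log\log\log|P(1)|}-1\,.$$
\end{thm}

The strongest bound that we know of in the literature is due to Bedert \cite{Bed}, who
removed one logarithm.

\begin{thm}
Under the assumptions of Theorem 1.1,
$$\NZ(P)\geq\frac{c}{1+\log M}\,\frac{\log\log|P(1)|}{\log\log\log|P(1)|}-1\,.$$
\end{thm}

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line.
Integrals and $L^p$ norms on the circle refer to normalized Lebesgue measure, and $|t-z|$ is
the distance on the circle.

We use two deep results. The first is the theorem of McGehee, Pigno, and Smith \cite{MPS}.
It contains Littlewood's $L^1$ conjecture, which was proved independently by Konyagin
\cite{Kon1}.

\begin{thm}
For all integers $s_1<\cdots<s_k$ and complex numbers $g_1,\ldots,g_k$,
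$$\Big\|\sum_{j=1}^k g_je^{is_jt}\Big\|_1\geq c\sum_{j=1}^k\frac{|g_j|}{j}\,.$$
\end{thm}

The second is a weak form of Dobrowolski's theorem \cite{Dob}. Here $\hgt$ is the absolute
logarithmic Weil height.

\begin{thm}
If $\alpha\neq0$ is algebraic of degree at most $r$ and is not a root of unity, then
$\hgt(\alpha)\geq cr^{-2}$.
\end{thm}

We put $\widehat\nu(k):=\int e^{-ikt}\,d\nu(t)$ for a measure $\nu$, and similarly for
functions. The spectrum $\spec G$ is the support of $\widehat G$. An interval of frequencies
or indices means the set of its integer points. A set is \emph{$\rho$-separated} if its
distinct points are at least $\rho$ apart. We use the kernels
$$\Phi_w(t):=\sum_{|k|<w}\Big(1-\frac{|k|}{w}\Big)e^{ikt}\geq0\,,\qquad V_w:=2\Phi_{2w}-\Phi_w\,.$$
Thus $\widehat V_w=1$ on $[-w,w]$, $\spec V_w\subset(-2w,2w)$, and $\|V_w\|_1\leq3$.
For a finite set $E\subset\Z$ let
\begin{equation}\label{norm}
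\begin{split}
\|G\|_E&:=\max\Big\{\Big|\int G\overline U\Big|:\ \spec U\subset E,\ \|U\|_\infty\leq1\Big\}\\
&\phantom{:}=\min\{\|\nu\|:\ \widehat\nu=\widehat G\text{ on }E\}\,.
\end{split}
\end{equation}
The two expressions agree by the Hahn--Banach theorem. Note that $\|G\|_E$ increases with $E$
and is at most $\|G\|_1$.

\section{New Results.}

\begin{thm}
Let $S\subset\Z$ be finite, let $P\in{\mathcal P}_{2n}(S)$ be self-reciprocal with
$|P(1)|\geq16$, and let $T(t):=P(e^{it})e^{-int}$. Then
$$\NZ^*(T)\geq\frac{c}{M^2}\,\frac{(\log|P(1)|)^2}{(\log\log|P(1)|)^6}-1\,.$$
\end{thm}

\begin{cor}
The same lower bound holds for $\NZ(P)$ for every self-reciprocal $P\in{\mathcal P}_n(S)$
with $|P(1)|\geq16$, whether $n$ is even or odd.
\end{cor}

\begin{cor}
If $T(t)=\sum_{j=0}^na_j\cos(jt)$ with integers $|a_j|\leq M$, and $|T(0)|\geq16$, then
$$\NZ^*(T)\geq\frac{c}{M^2}\,\frac{(\log|T(0)|)^2}{(\log\log|T(0)|)^6}-1\,.$$
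In particular, a sum of $N\geq16$ cosines with distinct non-negative integer frequencies has
at least $c(\log N)^2(\log\log N)^{-6}-1$ sign changes in a period.
\end{cor}

The bounds in Theorems 1.1 and 1.2 are positive only when $M=(\log|P(1)|)^{o(1)}$, and in
that range Theorem 2.1 gives $(\log|P(1)|)^{2-o(1)}$. Some power of $M$ has to appear in our
bound, since Belov and Konyagin \cite{BK} constructed non-negative cosine polynomials with
integer coefficients, $T(0)$ arbitrarily large, and $M\leq C(\log T(0))^3$. We do not determine
the true order in Littlewood's problem, and we do not claim that the exponent $2$ is optimal.

The main step is the following theorem, in which the coefficients need not be integers.

\begin{thm}
There is an absolute constant $C_0$ with the following property. Let $K\geq2$, and let
$W\geq1$ and $b\geq C_0K^8$ be powers of two. Let $F\geq0$ be a trigonometric polynomial with
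$\int F\leq K$, and let $B\supset\spec F$ be a nonempty finite set of integers such that
\begin{equation}\label{gap}
\|F\|_{[n-W,n+W]}\geq1\,,\qquad n\in B\,.
\end{equation}
Then $B$ meets at most $CK\log K$ of the intervals $[Wb^j,Wb^{j+1})$, $j=0,1,\ldots$.
\end{thm}

The example $F(t)=2k+2\sum_{j=0}^{k-1}\cos(b^jt)$ shows that this is sharp apart from the
factor $\log K$.

If $T$ has $d$ sign changes, then Lemmas 3.1--3.4 turn it into a polynomial $F$ to which
Theorem 2.4 applies with $K$ about $M\sqrt d$. Lemmas 3.5--3.8 prepare the proof of Theorem 2.4,
which uses a random Riesz product. Finally, Lemma 3.9 lets us bound $\log|T(0)|$ by the number
of intervals met by $B$, up to logarithmic factors.

Several ingredients come from earlier work. Multiplying $T$ by a polynomial with the same
sign changes and by $|1-e^{iQt}|^2$, and using integer determinants to reach a recurrence, are
ideas of Sahasrabudhe \cite{Sah} and Erd\'elyi \cite{Erd2}. The passage from piecewise periodic
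to piecewise constant coefficients follows \cite{Erd2} and \cite{Bed}. Theorem 1.3 was applied
to blocks of coefficients by Hanson \cite{Han}. We also use Bernstein's argument for the
absolute convergence of Fourier series in Lemma 3.1, and the classical factorization proof of
Paley's inequality in Lemma 3.7.

\section{Lemmas.}

In this section $M\geq1$ and $d\geq2$ are integers.

\begin{lem}
Let $G\not\equiv0$ be a real trigonometric polynomial whose set $Z$ of sign changes in a period
has at most $d$ elements, and let $m\in{\mathbb N}$. There is a real trigonometric polynomial
$\sigma$ of degree at most $2dm$ such that $\sigma G\geq0$, $|\sigma|\leq1$,
\begin{equation}\label{sign}
1-\sigma(t)^2\leq C\sum_{z\in Z}(1+m|t-z|)^{-3}\,,\qquad
\sum_k|\widehat\sigma(k)|\leq C\sqrt d\,\log(dm)\,.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma 3.1]
Let
$$\varphi(x):=\frac1\kappa\int_0^x\cos y\,\Big(\frac{\sin my}{\sin y}\Big)^4dy\,,$$
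where $\kappa\geq cm^3$ is chosen so that $\varphi(\pi/2)=1$. This is a sine polynomial with
odd frequencies less than $4m$. It increases on $[-\pi/2,\pi/2]$, has the sign of $\sin x$, and
satisfies $0\leq1-|\varphi(x)|\leq C(1+m|x|)^{-3}$ for $|x|\leq\pi/2$. Put
$$\sigma(t):=\pm\prod_{z\in Z}\varphi\Big(\frac{t-z}2\Big)\,.$$
Since $|Z|$ is even, this is a trigonometric polynomial. With the right choice of sign it has
all the required properties, except possibly the last.

The total variation of $\sigma$ is at most $2d$, so
$\|\sigma(\cdot+h)-\sigma\|_2^2\leq Cd|h|$. Parseval's formula with $h=\pi2^{-j-1}$ and the
Cauchy--Schwarz inequality give $\sum_{2^j\leq|k|<2^{j+1}}|\widehat\sigma(k)|\leq C\sqrt d$.
Now sum over $j$.
\end{proof}

We say that $(v_n)$ \emph{satisfies an $r$-term relation} on an interval $I$ if there are
rational $\pi_0,\ldots,\pi_{r-1}$, not all zero, such that $\sum_j\pi_jv_{u+j}=0$ whenever
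$[u,u+r-1]\subset I$.

\begin{lem}
Let $v_n$, $n\in I$, be integers of modulus at most $8M$. Let $\nu$ be a measure with
$\|\nu\|\leq1/8$, and let ${\mathcal V}\subset{\mathbb C}^r$ be a subspace of dimension at
most $e$, where $r>2e\log_2(8Mr)$. Suppose that every vector
$$(v_{u+j}-\widehat\nu(u+j))_{0\leq j<r}\,,\qquad[u,u+r-1]\subset I\,,$$
is within Euclidean distance $1/8$ of ${\mathcal V}$. Then $(v_n)$ satisfies an $r$-term
relation on $I$.
\end{lem}

\begin{proof}[Proof of Lemma 3.2]
It is enough to show that every $r\times r$ matrix $H=(v_{u_i+j})$ of such blocks is singular.
The matrix $(\widehat\nu(u_i+j))$ is an integral of matrices of rank one with unimodular
entries, so its trace norm is at most $r/8$. Hence $H$ is the sum of a matrix of rank at most
$e\leq r/2$ and a matrix of trace norm at most $r/4$. The $r-e$ smallest singular values of $H$
therefore have sum at most $r/4$, and so product at most $2^{-r/2}$. The others are at most
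$8Mr$. Thus $|\det H|\leq(8Mr)^e2^{-r/2}<1$, and $\det H$ is an integer.
\end{proof}

By the \emph{order} of $\theta\in2\pi{\mathbb Q}/2\pi\Z$ we mean the order of $e^{i\theta}$.

\begin{lem}
Suppose that integers $|v_n|\leq4M$ satisfy an $r$-term relation on an interval of length at
least $\exp(C\sqrt r\log(2Mr))$. Then, after $r$ terms are removed from each end, $(v_n)$ agrees
with a periodic sequence $\sum_\theta c_\theta e^{-in\theta}$ in which every $\theta$ has order
at most $2r^2$. Its least period is at most $(2r^2)^{2\sqrt r}$.
\end{lem}

\begin{proof}[Proof of Lemma 3.3]
On the shortened interval, which we may take to start at $0$, the sequence agrees with a
two-sided rational linear recurrence sequence. We denote this by $(v_n)$ too and assume that it
is not zero. Let $s<r$ be its minimal order and $A$ its companion matrix, which is invertible.
The matrices $H_n:=(v_{n+i+j})_{0\leq i,j<s}$ satisfy $H_n=A^nH_0$, and $\Delta:=\det H_0\neq0$
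by minimality.

As long as $n+2s$ is in the interval, $\Delta A^n=H_n\operatorname{adj}H_0$ is an integer matrix
with entries at most $s!(4M)^s$ in modulus. The same bound holds for the integer $\Delta$. If
$\alpha$ is an eigenvalue of $A$, then $\Delta\alpha^n$ is therefore an algebraic integer with
conjugates at most $s\cdot s!(4M)^s$ in modulus. Hence $n\hgt(\alpha)\leq Cr\log(2Mr)$. Taking
$n$ as large as possible, we see from Theorem 1.4 that $\alpha$ is a root of unity.

The distinct orders $q$ of the eigenvalues satisfy $\sum\phi(q)\leq r$, where $\phi$ is Euler's
function. As $\phi(q)\geq\sqrt{q/2}$, each $q$ is at most $2r^2$. As
$\sum_{p\mid q}(p-1)\leq2\phi(q)$, at most $2\sqrt r$ primes divide any of them. So their least
common multiple $Q'$ is at most $(2r^2)^{2\sqrt r}$. On each residue class modulo $Q'$, $v_n$ is
a polynomial in $n$ of degree less than $r$. It takes at most $8M+1$ values at more than
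$(8M+1)r$ points, so it is constant.
\end{proof}

From now on $T(t)=\sum_na_ne^{int}\not\equiv0$ is a trigonometric polynomial with
\begin{equation}\label{T}
a_{-n}=a_n\in\Z\,,\qquad|a_n|\leq M\,,\qquad\NZ^*(T)\leq d\,.
\end{equation}

\begin{lem}
Let $\lambda:=\log(2Md)$. There are an integer $Q\geq1$, a power of two $W\geq Q$, and a
trigonometric polynomial $F\geq0$, $F\not\equiv0$, such that
$$\log W\leq C\sqrt d\,\lambda^2\,,\qquad\int F\leq CM\sqrt d\,\lambda\,,$$
and the following holds. If $x\in\Z$ and $\|F\|_{[x-W,x+W]}<1$, then $\widehat F(x)=0$ and
$(a_n)$ has period $Q$ on $[x-2Q,x+2Q]$.
\end{lem}

\begin{proof}[Proof of Lemma 3.4]
Let $r:=\lceil C_1d\lambda\rceil$ with $C_1$ large, so that $r>2d\log_2(8Mr)$. Let $m:=Mr^5$,
and let $Z$ and $\sigma$ be given by Lemma 3.1 for $T$. Let $W$ be the least power of two
exceeding $\exp(C_2\sqrt d\lambda^2)$. The constant $C_2$ is large in terms of $C_1$, and the
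constants in Steps 1--3 do not depend on it.

Consider any trigonometric polynomial $U=\sum v_ne^{int}$ with integer coefficients
$|v_n|\leq4M$, and any $x\in\Z$, such that
\begin{equation}\label{quiet}
\|\sigma U\|_{[x-W,x+W]}\leq1/32\,.
\end{equation}

\emph{Step 1: $(v_n)$ is periodic near $x$.}
Multiply a measure given by \eqref{norm} and \eqref{quiet} by $\sigma$. We get $\nu$ with
$\|\nu\|\leq1/32$ and $\widehat\nu=\widehat{\sigma^2U}$ on $I:=\{n:|n-x|\leq W-2dm\}$. If
$[u,u+r-1]\subset I$ and $0\leq j<r$, then
$$v_{u+j}-\widehat\nu(u+j)=\int(1-\sigma(t)^2)\,U_u(t)\,e^{-ijt}\,,\qquad
U_u(t):=\sum_{|k|\leq5dm}v_{u+k}e^{ikt}\,.$$
If $Z$ is empty, this vanishes. Otherwise replace $t$ in $e^{-ijt}$ by the nearest point of $Z$.
By \eqref{sign} the error is at most
$$r\,\|\dist(\cdot,Z)(1-\sigma^2)\|_2\,\|U_u\|_2\leq Cr\cdot dm^{-3/2}\cdot M\sqrt{dm}
\leq\frac1{8\sqrt r}\,.$$
So Lemma 3.2 applies, with ${\mathcal V}$ spanned by the vectors $(e^{-ijz})_j$, $z\in Z$. By
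Lemma 3.3,
\begin{equation}\label{pattern}
v_n=\sum_\theta c_\theta e^{-in\theta}\,,\qquad|n-x|\leq3W/4\,,
\end{equation}
where all $\theta$ have order at most $2r^2$. Call the right-hand side, for $n\in\Z$, a
\emph{pattern}, and denote it by $\widetilde v_n$. Its least period $Q_0$ is at most $W/4$.

\emph{Step 2: the pattern is concentrated on $d$ fixed frequencies.}
For $|n-x|\leq Q_0$ we have
$\widehat{\sigma U}(n)=\sum_\theta c_\theta\sigma(\theta)e^{-in\theta}$. If
$|\varepsilon_\theta|=1$, then the polynomial
$$\frac{e^{ixt}}{Q_0}\sum_{\theta:\ Q_0\theta\in2\pi\Z}\varepsilon_\theta\Phi_{Q_0}(t-\theta)$$
is bounded by $1$ and equals $\varepsilon_\theta e^{ix\theta}$ at $\theta$. Testing
\eqref{quiet} against it gives $\sum|c_\theta\sigma(\theta)|\leq1/32$.

Let $\Theta$ be the set of all $\theta$ of order at most $2r^2$ with $|\sigma(\theta)|<1/2$. By
\eqref{sign} its points are within $Cd^{1/3}/m$ of $Z$, and they are at least $\pi/(2r^4)$
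apart. Hence
\begin{equation}\label{theta}
|\Theta|\leq d\,,\qquad\sum_{\theta\notin\Theta}|c_\theta|\leq1/16\,.
\end{equation}
Note that $\Theta$ does not depend on $U$ or $x$.

\emph{Step 3: all patterns have a small common period.}
For a prime $p$ let $d_p$ be the number of $\theta\in\Theta$ whose order is divisible by $p$.
Then $\sum_pd_p\leq d\log_2(2r^2)\leq Cd\lambda$.

Suppose that $p\mid Q_0$, so that $p\leq2r^2$. The sequence
$\widetilde v_{n+Q_0/p}-\widetilde v_n$ is nonzero, integer valued, and bounded by $8M$. All its
frequencies have order divisible by $p$. The corresponding roots of unity have degree at least
$p-1$, so the sequence satisfies no $(p-1)$-term relation on $\Z$. By \eqref{theta}, its
frequencies outside $\Theta$ contribute a measure of norm at most $1/8$. Lemma 3.2 now forces
$$p-1\leq2d_p\log_2(8Mp)\leq C\lambda d_p\,.$$
Thus the primes that divide the least period of some pattern satisfy
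$\sum(p-1)\leq Cd\lambda^2$, and there are at most $C\sqrt d\lambda$ of them. A prime power
dividing such a period is at most $2r^2$. So the least common multiple $Q$ of all these periods
satisfies $\log Q\leq C\sqrt d\lambda^2$. As $C_2$ is large, $W\geq10MQ$.

\emph{Step 4: conclusion.}
Take $U:=(2-2\cos Qt)T$ and $F:=32\sigma U\geq0$. Then
$$\int F\leq128M\sum_k|\widehat\sigma(k)|\leq CM\sqrt d\,\lambda\,.$$
If $\|F\|_{[x-W,x+W]}<1$, then \eqref{quiet} holds. So $v_n=2a_n-a_{n+Q}-a_{n-Q}$ has period $Q$
on the range in \eqref{pattern}. There $a_n$ is a polynomial of degree at most two on each
residue class modulo $Q$. It takes at most $2M+1$ values at more than $2(2M+1)$ points, so it is
constant. Hence $a_n$ has period $Q$ and $v_n=0$ for $|n-x|\leq W/2$, which also gives
$\widehat F(x)=0$.
\end{proof}

The next two lemmas are variants of Theorem 1.3. The first allows us to discard a part of the
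polynomial that is not too large in $L^2$.

\begin{lem}
Let $g(\theta)=\sum_{j=1}^kg_je^{is_j\theta}$ with integers $s_1<\cdots<s_k$. If
$|g|\leq|f_1|+|f_2|$ and $q\geq2$, then
$$\sum_{j=1}^k\frac{|g_j|}{j+q}\leq C\big(\|f_1\|_1+q^{-1/2}\|f_2\|_2\big)\,.$$
\end{lem}

\begin{proof}[Proof of Lemma 3.5]
Write $g=g'+g''$ with $|g'|\leq|f_1|$ and $|g''|\leq|f_2|$. Let
$\psi(x):=\max\{0,1-q\dist(x,\Z)\}$. Its Fourier coefficients are non-negative and have sum $1$.
Choose $\alpha,\beta\in[0,1]$ independently and uniformly, and let ${\mathcal M}$ multiply the
$s$th Fourier coefficient of a function by $\psi(s\alpha+\beta)$. Then ${\mathcal M}$ is a
contraction of $L^1$, and ${\mathbb E}\|{\mathcal M}g''\|_2^2\leq\|f_2\|_2^2/q$. So
$${\mathbb E}\|{\mathcal M}g\|_1\leq\|f_1\|_1+q^{-1/2}\|f_2\|_2\,.$$
Put $\psi_j:=\psi(s_j\alpha+\beta)$, and let $N_j$ count the $j'<j$ with $\psi_{j'}\neq0$.
Theorem 1.3 gives $\|{\mathcal M}g\|_1\geq c\sum_j|g_j|\psi_j/(1+N_j)$. The $\psi_j$ are pairwise
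independent, so ${\mathbb E}(N_j\mid\psi_j)\leq2j/q$. Since ${\mathbb E}\psi_j=1/q$, Jensen's
inequality yields ${\mathbb E}(\psi_j/(1+N_j))\geq1/(q+2j)$.
\end{proof}

In Lemmas 3.6--3.8, $F$, $B$, $K$, $W$, and $b$ are as in Theorem 2.4. We call $n\in B$ a
\emph{$u$-edge} if $B\cap[n-u,n)=\emptyset$. Choosing points greedily from right to left gives
the following fact.
\begin{equation}\label{greedy}
\parbox{0.85\textwidth}{If $x'\in B$ and $(x,x']$ contains no $\rho$-edge, then $B\cap[x,x']$
has a $\rho$-separated subset with at least $(x'-x)/(2\rho)$ elements.}
\end{equation}

The point of the next lemma is that the edge may be anywhere, while the frequencies on the
right-hand side lie in an annulus about $0$.

\begin{lem}
Let $w,u,v$ be powers of two with $32w\leq u\leq v$. Let $n$ be a $u$-edge, and let
$x_1<\cdots<x_k$ be a $w$-separated subset of $B\cap[n,n+v]$ that is maximal under inclusion.
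Let $G\geq0$ be a trigonometric polynomial whose spectrum is within distance $w$ of $B$. Then for
$q\geq2$ and $E:=\{l:w\leq|l|\leq5v\}$,
$$\sum_{j=1}^k\frac{\|G\|_{[x_j-w,x_j+w]}}{j+q}
\leq C\log\Big(\frac{2v}u\Big)\big(\|G\|_E+q^{-1/2}\|G\|_1\big)\,.$$
\end{lem}

\begin{proof}[Proof of Lemma 3.6]
Put $\mu:=u/(2w)$, $D:=2v/w$, and $\kappa:=\log(2v/u)$. Let $V$ be the trigonometric polynomial
whose coefficients equal $1$ on $[0,v/w]$, vanish outside $(-\mu,v/w+\mu)$, and are linear in
between. For $|\theta|\leq\pi$ we have
$|V(\theta)|\leq C\min\{D,|\theta|^{-1},\mu^{-1}\theta^{-2}\}$, so $\|V\|_1\leq C\kappa$. Define
$$H(t,\theta):=\int V_{2w}(t-y)V(\theta-wy)e^{-iny}G(y)\,dy=\sum_s\widehat V(s)H_s(t)e^{is\theta}\,,$$
where $H_s(t):=\sum_l\widehat V_{2w}(l)\widehat G(n+sw+l)e^{ilt}$. The integers
$s_j:=\lfloor(x_j-n)/w\rfloor$ are distinct, $\widehat V(s_j)=1$, and
$\|H_{s_j}\|_1\geq\|G\|_{[x_j-w,x_j+w]}$.

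Suppose that $-\mu<s\leq s_j-6$ and $H_s\not\equiv0$. Then $n+sw$ is within $5w$ of a point of
$B$. This point lies in $[n,x_j-w]$, because $n$ is a $u$-edge. By maximality, $n+sw$ is within
$6w$ of one of $x_1,\ldots,x_{j-1}$. Hence at most $13j$ of the frequencies of $H$ in $\theta$ are
less than or equal to $s_j$.

Next we majorize $H$. We have $|V_{2w}|\leq{\mathcal A}:=2\Phi_{4w}+\Phi_{2w}$. Since $V=V*V_D$,
we also have $|V|\leq{\mathcal A}':=|V|*(2\Phi_{2D}+\Phi_D)$. As $G\geq0$,
$$|H(t,\theta)|\leq\int{\mathcal A}(t-y){\mathcal A}'(\theta-wy)G(y)\,dy\,.$$
The kernel has degree at most $5v$ in $y$. Choose $\nu$ with $\widehat\nu=\widehat G$ on $E$ and
$\|\nu\|=\|G\|_E$. The last integral does not change if $G$ is replaced by
$(\nu-\nu*V_w)+G*V_w$. Let $f_1(t,\theta)$ and $f_2(t,\theta)$ be the contributions of these two
terms. Then
$$\iint|f_1|\leq C\kappa\|G\|_E\,,\qquad\iint|f_2|\leq C\kappa\|G\|_1\,.$$
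The function ${\mathcal A}(t-y)(G*V_w)(y)$ has degree at most $6w$ in $y$. So $f_2$ has degree at
most $6$ in $\theta$, and $\|f_2(t,\cdot)\|_2\leq C\|f_2(t,\cdot)\|_1$. Apply Lemma 3.5 to
$H(t,\cdot)$ and integrate in $t$.
\end{proof}

Take $G=F$, $n=\min B$, $w=W$, $q=2$, and $u=v$ large. By \eqref{gap},
\begin{equation}\label{size}
\text{every $W$-separated subset of $B$ has at most $e^{CK}$ elements.}
\end{equation}

Put $\rho_j:=Wb^j$. The \emph{scale} of a number $y\geq W$ is the $j\geq0$ with
$\rho_j\leq y<\rho_{j+1}$. For $j\geq0$ let $\ell(j)$ be the largest integer $\ell\in[0,j]$ for
which there is a $\rho_j$-edge $n$ such that
\begin{equation}\label{rich}
\text{$B\cap[n,n+\rho_{j+1}]$ has a $\rho_{j-\ell}$-separated subset of size at least $b^{\ell/2}$.}
\end{equation}
The value $\ell=0$ is always possible, and $\ell(j)\leq CK$ by \eqref{size}. The \emph{shadow} of
$j$ is the interval
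$$I(j):=[\,j-4\ell(j)-2,\ j+2\,]\,.$$
Its length is $|I(j)|=4\ell(j)+5$. We show that near every edge there is a point whose distances
to the rest of $B$ have their scales in few shadows.

\begin{lem}
Let $u\geq W$ be an integer and let $n$ be a $u$-edge. There is an $n^*\in B\cap[n,n+u]$ such that
the scales of all the distances $|x-n^*|\in[W,u]$, $x\in B$, can be covered by $C\log K$ shadows.
\end{lem}

\begin{proof}[Proof of Lemma 3.7]
Let $\eta:=\|F\|_{[n-u,n+u]}$, so that $1\leq\eta\leq K$. We prove by induction on $u$ that
$C(1+\log_2\eta)$ shadows suffice. Put $y_0:=u$, and let $y_{i+1}$ be the largest element of
$(B-n)\cap[0,y_i/16]$. The elements of $B-n$ in $(y_{i+1},y_i]$ then exceed $y_i/16$. If
$y_{144}<4W$, we take $n^*:=n$. Only a bounded number of scales occur, and each is in its own
shadow.

Assume that $y_{144}\geq4W$. Take a measure realizing $\eta$ in \eqref{norm}, multiply it by
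$e^{-int}$, and convolve with $V_{\lfloor u/2\rfloor}$. Since $n$ is a $u$-edge, the result $G$ has
no negative frequencies. Also $\|G\|_1\leq3\eta$ and $\widehat G(k)=\widehat F(n+k)$ for
$0\leq k\leq u/2$. Factor $G=G_1G_2$ in the Hardy space $H^2$ with
$\|G_1\|_2^2=\|G_2\|_2^2=\|G\|_1$. Let $\Pi_i$ and $\Pi_i'$ be the projections onto the frequencies
in $[y_i/4,2y_i]$ and in $[0,y_i/4)$, respectively. On $[y_i/2,2y_i]$ the coefficients of $G$ are
those of $(\Pi_iG_1)G_2+(\Pi_i'G_1)(\Pi_iG_2)$. The intervals $[y_i/4,2y_i]$ are disjoint, so
$$\sum_{i=1}^{144}\|G\|_{[y_i/2,2y_i]}^2
\leq\|G\|_1\sum_{i=1}^{144}\big(\|\Pi_iG_1\|_2+\|\Pi_iG_2\|_2\big)^2\leq4\|G\|_1^2\leq36\eta^2\,.$$
Thus for some $1\leq i\leq144$, with $y:=y_i$, we have $\|F\|_{[n+y/2,n+2y]}\leq\eta/2$.

Let $u'$ be the largest integer in $[0,y/4]$ for which $[n+3y/4,n+y]$ contains a $u'$-edge $n'$.
Then $\|F\|_{[n'-u',n'+u']}\leq\eta/2$. If $u'<W$, put $n^*:=n'$. Otherwise let $n^*$ be given by
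the induction hypothesis for $n'$ and $u'$. In both cases $3y/4\leq n^*-n\leq5y/4$. It remains to
cover the scales of the distances in $[\max\{u',W\},u]$ by a bounded number of shadows.

Suppose that $x\in B$ and $4y\leq|x-n^*|\leq u$. Since $n$ is a $u$-edge, $4y<x-n\leq2u$. So
$x-n\in[y_{i'}/16,2y_{i'}]$ for some $i'<i$, and $x-n^*\in[y_{i'}/32,2y_{i'}]$. This gives a
bounded number of scales.

The remaining distances have scales in $[j',j+1]$, where $j$ is the scale of $y$ and $j'$ is that
of $\max\{u',W\}$. We claim that $[j',j+1]\subset I(j)$. This is clear if $j'\geq j-1$. Otherwise
$u'<\rho_{j'+1}\leq y/4$, so $[n+3y/4,n+y]$ contains no $\rho_{j'+1}$-edge. Put $\ell:=j-j'-1\geq1$.
By \eqref{greedy}, $B\cap[n,n+y]$ has a $\rho_{j-\ell}$-separated subset of size at least
$b^\ell/8\geq b^{\ell/2}$. As $n$ is a $\rho_j$-edge, $\ell(j)\geq\ell$, and the claim follows.
\end{proof}

Call $j\geq1$ \emph{eligible} if $\ell(j)\geq1$ or if $[\rho_j/2,\rho_{j+1}]$ contains a
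$\rho_{j-1}$-edge. Since $B$ is finite and $\ell(j)\leq CK$, only finitely many $j$ are eligible.
Put
$$E_j:=\{k\in\Z:\ \rho_{j-\ell(j)-1}\leq|k|\leq\rho_{j+2}\}\,.$$

\begin{lem}
Let $j$ be eligible with $j_-:=\min I(j)\geq0$. There are finitely many points $n_i^*\in B$ and
weights $\omega_i>0$, with $\omega:=\sum_i\omega_i\geq c|I(j)|$, that have the following
properties.

{\rm(a)} For each $i$, the scales of the distances $|x-n_i^*|\in[W,\rho_{j_-}]$, $x\in B$, can be
covered by $C\log K$ shadows.

{\rm(b)} If $R\geq0$ is a trigonometric polynomial of degree at most $\rho_{j_-}$ and
$\int FR\leq K$, then
$$\|FR\|_{E_j}\geq\sum_i\omega_i\|FR\|_{[n_i^*-W,n_i^*+W]}-\frac\omega4\,.$$
\end{lem}

\begin{proof}[Proof of Lemma 3.8]
Let $\ell:=\ell(j)$. If $\ell=0$, apply Lemma 3.7 to a $\rho_{j-1}$-edge in
$[\rho_j/2,\rho_{j+1}]$. We get a point $n^*$ with $[n^*-W,n^*+W]\subset E_j$, and we give it
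weight $1$.

Let $\ell\geq1$, and let $n$ be as in \eqref{rich}. Put $w:=\rho_{j-\ell}$, and extend the set in
\eqref{rich} to a maximal $w$-separated subset $x_1<\cdots<x_k$ of $B\cap[n,n+\rho_{j+1}]$. Let
$n_i\geq n$ be the largest $\rho_{j-4\ell}$-edge not exceeding $x_i$. As $\ell<4\ell\leq j$,
condition \eqref{rich} fails with $4\ell$ in place of $\ell$. So \eqref{greedy} gives
$$x_i-n_i<2b^{2\ell}\rho_{j-4\ell}=2\rho_{j-2\ell}\,.$$
Lemma 3.7 for $n_i$ and $u=\rho_{j-4\ell}$ yields a point $n_i^*$ that satisfies (a) and
$$[n_i^*-W,n_i^*+W]\subset[x_i-w,x_i+w]\,.$$
Apply Lemma 3.6 with $G=FR$, $u=\rho_j$, $v=\rho_{j+1}$, and $q=b^{1/4}$. It gives the inequality
in (b) with $\omega_i:=c/((i+q)\log b)$ and with $Kb^{-1/8}$ in place of $\omega/4$. Since
$k\geq b^{\ell/2}$, we have $\omega\geq c\ell$. Finally $Kb^{-1/8}\leq C_0^{-1/8}\leq\omega/4$ if
$C_0$ is large.
\end{proof}

We return to the polynomial $T$ in \eqref{T}. Let $Q$, $W$, and $F$ be given by Lemma 3.4, let
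$K\geq\max\{2,\int F\}$, and put
\begin{equation}\label{B}
B:=\{x\in\Z:\ \|F\|_{[x-W,x+W]}\geq1\}\,.
\end{equation}
This set is finite and symmetric, and it contains $\spec F$. Let
$$T_1(t):=Q\,\Phi_Q(t)T(t)=\sum_nc_ne^{int}\,.$$
Then $c_{-n}=c_n\in\Z$, $|c_n|\leq MQ^2$, and $\sum c_n=Q^2T(0)$. By Lemma 3.4,
\begin{equation}\label{const}
c_{x-1}=c_x=c_{x+1}\,,\qquad x\notin B\,.
\end{equation}
For integers $x$ and $h\geq1$ define
$$A(x):=\sum_{n<x}c_n+\frac{c_x}2\,,\qquad D_h(x):=A(x+h)-2A(x)+A(x-h)\,,$$
and $\beta(h):=\max_x|D_h(x)|$. By \eqref{const}, $D_h(x)=0$ unless $x$ is within $h$ of $B$. Since
$D_{2h}(x)=D_h(x+h)+2D_h(x)+D_h(x-h)$, we have
\begin{equation}\label{double}
\beta(2h)\leq4\beta(h)\,.
\end{equation}
Our last lemma says that $\beta$ hardly grows across a gap in $B$.

\begin{lem}
Let $X,Y,h$ be integers such that $X\geq W$, $h\geq4X$, $Y\geq Cd^2K^2h$, and
$B\cap[X,Y]=\emptyset$. Then
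$$\beta(h)\leq C\sqrt d\,\log(dKh)\,\beta(4X)\,.$$
\end{lem}

\begin{proof}[Proof of Lemma 3.9]
By \eqref{const} and evenness, $c_n$ has a single value $c^*$ for $X\leq|n|\leq Y$. So, for a
suitable constant $A_0$, the function $\widetilde A(x):=A(x)-c^*x-A_0$ vanishes on $[-Y,-X]$ and is
constant on $[X,Y]$. For $|x|\leq X$ we have $\widetilde A(x)=D_{4X}(x-4X)$. Hence
$|\widetilde A|\leq\beta(4X)$ on $[-Y,Y]$, and
\begin{equation}\label{low}
|D_h(x)|\leq4\beta(4X)\,,\qquad|x|\leq Y/2\,.
\end{equation}

Next, let $x_1,\ldots,x_k\in B$ be $h$-separated and lie in an interval of length $Y/2$. We claim
that $k\leq K^2$. Choose $U_i$ with $|U_i|\leq1$, $\spec U_i\subset[x_i-W,x_i+W]$, and
$\int F\overline{U_i}\geq1$. For $i\neq i'$ the spectrum of $U_i\overline{U_{i'}}$ lies in
$\pm[X,Y]$, where $\widehat F$ vanishes. The claim follows from
$$k^2\leq\int F\cdot\int F\Big|\sum_iU_i\Big|^2\leq kK^2\,.$$

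Now let
$$G(t):=T_1(t)(1-\cos ht)\cot(t/2)=T_1(t)\Big(2\sum_{l=1}^{h-1}\sin lt+\sin ht\Big)\,.$$
Then $\widehat G=iD_h$, and $G$ has at most $d+2\leq2d$ sign changes. Let $\tau$ be given by
Lemma 3.1 for $G$ and $m:=\lceil C_3dK^2h\rceil$, where $C_3$ is a large absolute constant. Its
degree is at most $4dm$, and the assumption on $Y$ ensures that $16dm+2h\leq Y/2$. Since
$\tau G\geq0$ and $|\tau|\leq1$, \eqref{low} gives, for every $x\in\Z$,
$$|\widehat{\tau^2G}(x)|\leq\int\tau G\leq4\beta(4X)\sum_l|\widehat\tau(l)|
\leq C\sqrt d\,\log(dKh)\,\beta(4X)\,.$$
By the claim, at most $5hK^2$ integers $y$ with $|y-x|\leq8dm$ have $D_h(y)\neq0$. Also
$\|1-\tau^2\|_1\leq Cd/m$ by \eqref{sign}. So the $x$th Fourier coefficient of $(1-\tau^2)G$ has
modulus at most
$$5hK^2\cdot\frac{Cd}m\cdot\beta(h)\leq\frac{\beta(h)}2\,.$$
Add the last two estimates and take the maximum over $x$.
\end{proof}

\section{Proof of the New Results.}

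\begin{proof}[Proof of Theorem 2.4]
Suppose that $j\geq2$ and $x\in B\cap[\rho_j,\rho_{j+1})$. Let $n$ be the largest $\rho_{j-1}$-edge
not exceeding $x$. If $n\geq\rho_j/2$, then $j$ is eligible. Otherwise $x>n+\rho_j/2$, and
consecutive points of $B\cap[n,x]$ are at most $\rho_{j-1}$ apart. So $B\cap[n,n+\rho_j/2]$ has a
$\rho_{j-1}$-separated subset of size at least $b/4\geq b^{1/2}$. Then $\ell(j-1)\geq1$, and $j-1$ is
eligible. It is therefore enough to show that at most $CK\log K$ indices are eligible.

Call the shadow of an eligible index \emph{dominant} if it meets no shadow of more than twice its
length. Fix a maximal family ${\mathcal F}$ of pairwise disjoint dominant shadows. From the shadow
of an eligible $j$ we can pass repeatedly to an intersecting shadow of more than twice the length,
whose index is again eligible, until we reach a dominant shadow $I'$. Then $j$ is within $|I'|$ of
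$I'$. Moreover, $I'$ meets some $I\in{\mathcal F}$, and $|I'|\leq2|I|$. So the number of eligible
indices is at most $C\sum_{I\in{\mathcal F}}|I|$. Observe also that
\begin{equation}\label{four}
\text{every shadow meets at most four members of ${\mathcal F}$,}
\end{equation}
since each member that it meets has at least half its length.

At most one member of ${\mathcal F}$ contains a negative integer, and its length is at most $CK$.
Let the other members be $I(j_1),\ldots,I(j_k)$, with $j_1<\cdots<j_k$. It remains to prove that
\begin{equation}\label{goal}
\sum_{s=1}^k|I(j_s)|\leq CK\log K\,.
\end{equation}

Let $\xi_1,\ldots,\xi_k\in\{0,1\}$ be independent with mean $p:=c_1/\log K$, where $c_1>0$ is a
small absolute constant. Put $R_0:=1$. Given $R_{s-1}$, choose $U_s$, depending only on
$\xi_1,\ldots,\xi_{s-1}$, such that $|U_s|\leq1$, $\spec U_s\subset E_{j_s}$, and
$$\int FR_{s-1}\overline{U_s}=\|FR_{s-1}\|_{E_{j_s}}\,.$$
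Set $R_s:=R_{s-1}(1-\xi_s\operatorname{Re}U_s)\geq0$. Then
\begin{equation}\label{drop}
0\leq\int FR_s=\int FR_{s-1}-\xi_s\|FR_{s-1}\|_{E_{j_s}}\leq K\,.
\end{equation}
Since the shadows are disjoint, induction shows that $\widehat R_s(0)=1$ and that every nonzero
frequency $l$ of $R_s$ satisfies
\begin{equation}\label{freq}
\tfrac12\rho_{j_t-\ell(j_t)-1}\leq|l|\leq2\rho_{j_t+2}\qquad\text{for some $t\leq s$ with $\xi_t=1$.}
\end{equation}
In particular, $\deg R_{s-1}+W\leq\rho_{\min I(j_s)}$.

Fix $s$, and let $n_i^*$ and $\omega_i$ be given by Lemma 3.8 for $j_s$. They are not random.
Suppose that $\widehat{FR_{s-1}}$ and $\widehat F$ differ somewhere on $[n_i^*-W,n_i^*+W]$. Then
there are an $x\in B$ and a nonzero frequency $l$ of $R_{s-1}$ with $|x+l-n_i^*|\leq W$. By
\eqref{freq}, the distance $|x-n_i^*|$ lies in $[W,\rho_{\min I(j_s)}]$, and its scale lies in
$I(j_t)$ for some $t<s$ with $\xi_t=1$. By Lemma 3.8(a) and \eqref{four}, this $t$ belongs to a
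fixed set of at most $C\log K$ indices. So the event in question has probability at most
$Cp\log K\leq1/2$. Outside it, $\|FR_{s-1}\|_{[n_i^*-W,n_i^*+W]}\geq1$ by \eqref{gap}.
Lemma 3.8(b) now gives
$${\mathbb E}\|FR_{s-1}\|_{E_{j_s}}\geq\frac\omega2-\frac\omega4\geq c|I(j_s)|\,.$$
The variable $\xi_s$ is independent of $R_{s-1}$. Taking expectations in \eqref{drop} and summing
over $s$, we obtain $cp\sum_s|I(j_s)|\leq K$. This is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
Let $d:=\max\{2,\NZ^*(T)\}$ and $L:=\log|T(0)|=\log|P(1)|$. Then \eqref{T} holds, and
$d\leq2(\NZ^*(T)+1)$. It suffices to prove that
\begin{equation}\label{main}
L\leq CM\sqrt d\,(\log L)^3\,.
\end{equation}
We may assume that $L$ is large and that $M\sqrt d\leq L$. We use the notation introduced before
Lemma 3.9, with $K:=CM\sqrt d\log L$. Let $b$ be the least power of two exceeding $L^{20}$. Then
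Theorem 2.4 applies to the set $B$ in \eqref{B}, and $b$ exceeds the quantity $Cd^2K^2$ in
Lemma 3.9. Put $J:=|B|+1$. Lemma 3.4 and \eqref{size} give
\begin{equation}\label{logs}
\log(MQWJ)\leq CK\log L\,.
\end{equation}
If $MJ>e^{L/10}$, this proves \eqref{main}. So assume that $MJ\leq e^{L/10}$, and let $h$ be the
power of two in $[e^{L/2},2e^{L/2})$.

We first bound $\beta(h)$ from below. At least $e^L/M$ of the integers $c_n$ are nonzero. By
\eqref{const}, $\Z$ splits into at most $J$ intervals on each of which $c_n$ is constant. So $c_n$
is a nonzero constant on $e^{9L/10}$ or more consecutive indices, and $|A(x+h)-A(x)|\geq h$ for some
$x$. On the other hand,
$$A(x+h)-A(x)=-\sum_{s\geq1}D_h(x+sh)\,,$$
and at most $3J$ terms of this sum are nonzero. Hence
\begin{equation}\label{lower}
\beta(h)\geq\frac h{3J}\geq e^{L/3}\,.
\end{equation}

We now bound $\beta(h)$ from above. For $h'\leq W$ we have trivially $\beta(h')\leq2WMQ^2$. If
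$h>W$, we pass from $W$ to $h$ through powers of two. Call $j\geq0$ occupied if $B$ meets
$[\rho_j,\rho_{j+1})$. By Theorem 2.4 the number $N_0$ of occupied indices is at most $CK\log K$.
The other indices form at most $N_0+1$ maximal intervals $[j',j'']$, the last of which has
$j''=\infty$. For each of these, Lemma 3.9 with $X=\rho_{j'}$ and $Y=bh'$ gives
$$\beta(h')\leq L^C\beta(4\rho_{j'})\qquad\text{whenever}\quad
4\rho_{j'}\leq h'\leq\min\{h,\rho_{j''}/2\}\,.$$
At most $C(N_0+1)\log b$ of the doublings between $W$ and $h$ lie outside these ranges. By
\eqref{double} each of them costs a factor of at most $4$. Together with \eqref{logs} this yields
$$\log\beta(h)\leq\log(2WMQ^2)+C(N_0+1)\log L\leq CK(\log L)^2\,.$$
Comparison with \eqref{lower} proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary 2.2]
For even $n$ use $\NZ(P)\geq\NZ^*(T)$. For odd $n$ the polynomial $\widetilde P(z):=(1+z)P(z)$ is
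self-reciprocal with $n+1$ in place of $n$. Its coefficients are integers of modulus at most $2M$,
and $\widetilde P(1)=2P(1)$. As $\NZ(\widetilde P)+1=\NZ(P)+2\leq2(\NZ(P)+1)$, the even case gives
the result with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Corollary 2.3]
The Fourier coefficients of $2T$ form an even sequence of integers of modulus at most $2M$. So
$2T(t)=P(e^{it})e^{-int}$ for a polynomial $P$ to which Theorem 2.1 applies. For a sum of $N$
cosines we have $M=1$ and $T(0)=N$.
\end{proof}

\end{document}
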